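\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\com}{\mathbb{C}}
\newcommand{\proj}{\mathbf{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bH}{\mathsf{H}}
\newcommand{\bV}{\mathsf{V}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\lang}{\left\langle}
\newcommand{\rang}{\right\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\gl}{gl}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Loc}{Loc}

\newtheorem{tm}{Theorem}
\newtheorem{pr}{Proposition}[section]
\newtheorem{lm}[pr]{Lemma}
\newtheorem{cor}[pr]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Virasoro constraints for target curves\\ modulo rational equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

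\begin{abstract}
The Virasoro constraints of a nonsingular target curve, absolute or relative, are shown to hold before integration: each constraint is a rational equivalence of $0$-cycles on the moduli space of stable maps. The descendent $0$-cycles are determined up to rational equivalence in terms of branched covers. Although only algebraic classes are inserted, the constraints of Okounkov and Pandharipande for the odd cohomology follow, as identities in the homology of the moduli space.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Overview}

The Virasoro constraints of Eguchi, Hori, Xiong, and Katz \cite{EHX} were proven for targets with semisimple quantum cohomology by Givental and Teleman \cite{Gi,Te}. Okounkov and Pandharipande \cite{OP} proved them for curves, allowed relative conditions, and found a second family of constraints for the odd cohomology. The relative constraints have recently been extended to orbifold curves \cite{HJ}, and relative Virasoro operators are studied further in \cite{GWY}. A proof of the absolute constraints for all nonsingular projective varieties has been announced by Liu and Wang \cite{LW}. In all of these works, the constraints are identities between numbers.

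For a target curve, the terms of a constraint are the degrees of $0$-cycles on a single moduli space. The Chow group of $0$-cycles of that space is in general infinite dimensional, so the degrees retain very little of the cycles. We strengthen the theorem of \cite{OP} as follows:
\begin{enumerate}
\item[(i)] the relative Virasoro constraints of every nonsingular curve are rational equivalences,
\item[(ii)] all descendent $0$-cycles are computed up to rational equivalence,
\item[(iii)] both families of constraints with odd insertions are derived from (i).
\end{enumerate}
Of the Virasoro theorems quoted above, we use only the case of $\proj^1$ relative to one point.

Earlier results on the Gromov-Witten cycles of curves concern their images in the moduli space of curves. These images are tautological in Chow for $\proj^1$ \cite{FP} and in cohomology for all target curves \cite{Ja}. The closest work to (ii) is the cycle-valued Gromov-Witten/Hurwitz correspondence of Nesterov, Schimpf, and Schmitt \cite{NSS}, obtained by wall-crossing.

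\subsection{Descendent $0$-cycles}

\subsubsection{}
We work over $\com$. Chow groups have rational coefficients. Let $X$ be a connected nonsingular projective curve of genus $h$ with distinct points $q_1,\dots,q_m$, where $m\ge0$. Let
$$c=c_1\big(T_X(-q_1-\dots-q_m)\big)\in A^1(X),\qquad \chi=\deg c=2-2h-m.$$
We represent $c$ by any divisor with support disjoint from the $q_j$.

Fix $d\geq 0$ and partitions $\eta^1,\dots,\eta^m$ of $d$. For a finite set $N$, let $M_N$ be the moduli space of degree $d$ stable relative maps to $X$ with markings $N$ and profile $\eta^j$ over $q_j$. The domains may be disconnected, and we take the disjoint union over all genera $g$. The preimages of $q_j$ are labelled by the parts of $\eta^j$, so our degrees are $\prod_j|\Aut\eta^j|$ times those of \cite{OP}. The virtual dimension is
$$2g-2+d\chi+\sum_j\ell(\eta^j)+|N|.$$

For $\gamma\in A^*(X)$, the insertion $\tau_a(\gamma)$ at the marking $i$ is $\psi_i^a\ev_i^*(\gamma)$. It is zero for $a<0$. For a product of insertions $\Gamma$, let
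$$\lang\Gamma\rang\in A_0(M_N)$$
be the $0$-dimensional part of $\Gamma\cap[M_N]^{vir}$. Its degree is the usual Gromov-Witten invariant.

These cycles are far from being determined by their degrees. For $m=0$, the space of connected degree $1$ maps of genus $h$ is birational to $X^N$, and the cycles $\lang\prod\tau_0(x_i)\rang$ span its group of $0$-cycles. For $h\ge1$ and $|N|\ge2$, the group is infinite dimensional in the sense of Mumford \cite{Mu}.

\subsubsection{}
The constraints will be relations on $M_{N\cup0}$, where $0$ is an additional marking. We need two ways of producing cycles there.

For $i\in N$, the morphism
$$s_i:M_N\to M_{N\cup 0}$$
attaches at the marking $i$ a contracted $\proj^1$ carrying $i$ and $0$.

Let $y\in X$ be different from the $q_j$. On the locus of $M_{N\cup\{+,-\}}$ where both $+$ and $-$ map to $y$, there is a morphism $\iota$ to $M_{N\cup0}$ which joins $+$ and $-$ by a contracted $\proj^1$ carrying $0$. Let $\lang\delta_{a,b}(y)\,\Gamma\rang$ be the $0$-dimensional part of
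$$\iota_*\Big(\psi_+^a\psi_-^b\,\Gamma\cap(y,y)^![M_{N\cup\{+,-\}}]^{vir}\Big).$$
We extend $\delta_{a,b}$ linearly to divisors.

A component of $M_{N\cup0}$ is \emph{exceptional} if the connected component of the domain containing $0$ has degree $0$, genus $0$, and exactly three markings. These components account for the classical terms in the string and divisor equations.

\subsubsection{}
For $k\ge-1$, let $P_k(x)=x(x+1)\cdots(x+k)$, with $P_{-1}=1$. For $\gamma\in A^p(X)$, let
$$R_k\tau_a(\gamma)=P_k(a+p)\,\tau_{a+k}(\gamma)+P_k'(a+p)\,\tau_{a+k-1}(c\gamma).$$
Given $\Gamma=\prod_{i\in N}\tau_{a_i}(\gamma_i)$ with $\gamma_i\in A^{p_i}(X)$, define $\bV_k(\Gamma)$ to be the restriction to the nonexceptional components of
\begin{multline}\label{V}
-\lang R_k\tau_1(1)\cdot\Gamma\rang
+\sum_{i\in N}s_{i*}\Big\langle R_k\tau_{a_i}(\gamma_i)\prod_{j\ne i}\tau_{a_j}(\gamma_j)\Big\rangle\\
+\frac12\sum_{\substack{a+b=k-2\\ a,b\ge0}}(a+1)!\,(b+1)!\,\lang\delta_{a,b}(c)\,\Gamma\rang .
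\end{multline}
In the first term, $R_k\tau_1(1)$ is inserted at the marking $0$. For $k\geq1$, nothing is lost by the restriction, since $\psi_0$ vanishes on the exceptional components.

\begin{tm}\label{main}
For every curve $X$, all relative conditions, all $\Gamma$, and all $k\ge-1$,
$$\bV_k(\Gamma)=0\quad\text{in}\quad A_0(M_{N\cup0}).$$
\end{tm}

The equation $\deg\bV_k(\Gamma)=0$ is the even Virasoro constraint $L_k$ of \cite{OP}. For example, $k=2$ and $N=\emptyset$ give the rational equivalence
$$6\lang\tau_3(1)\rang+11\lang\tau_2(c)\rang=\tfrac12\lang\delta_{0,0}(c)\rang .$$
Relations in $A_0(\Mbar_{g,n})$ are obtained by restricting to connected domains and pushing forward.

Liu and Wang \cite[Section 3]{LW} write the first order terms of the numerical constraints as integrals over the universal curve. For a target curve, their integrand is formally the Euler class of the $k$-jets of a residual ramification divisor of degree $k$. This makes Theorem \ref{main} plausible, but it does not account for contracted components and plays no role in our proof.

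\subsubsection{}
The stationary $0$-cycles are sums of branched covers. Let $\cS(z)=\frac{\sinh(z/2)}{z/2}$. For $a\ge0$ and a possibly empty partition $\lambda$, let
$$\theta_a(\lambda)=\frac{\prod\lambda_j}{|\lambda|!}\;[z^{2g}]\;\cS(z)^{|\lambda|-1}\prod_j\cS(\lambda_jz),
\qquad 2g=a+2-|\lambda|-\ell(\lambda).$$
The coefficient vanishes unless $g=g(a,\lambda)$ is a nonnegative integer. Up to normalization, these are the completion coefficients of \cite{OPH}.

Let $x_i$, $i\in N$, be distinct points different from the $q_j$. Let $f$ be a cover of $X$ by a nonsingular, possibly disconnected curve, with labelled profiles $\eta^j$ and no branching outside the $q_j$ and $x_i$. Choose subsets $B_i\subset f^{-1}(x_i)$ containing all ramification points over $x_i$. Let $\lambda^i$ be the partition formed by the local degrees of $f$ along $B_i$.

Define a stable map $f_B$ by attaching along each $B_i$ a contracted connected stable curve of genus $g(a_i,\lambda^i)$ which carries the marking $i$ and has only rational components. If the genus is $0$ and $B_i$ is a single point, we simply mark that point. Let $[f_B]$ be the corresponding $0$-cycle of degree $1$.

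\begin{tm}\label{stat}
$$\Big\langle\prod_{i\in N}\tau_{a_i}(x_i)\Big\rangle=\sum_f\frac1{|\Aut f|}\sum_B\ \prod_{i\in N}\theta_{a_i}(\lambda^i)\ [f_B]\quad\text{in}\quad A_0(M_N).$$
\end{tm}

Formula \eqref{loc} and Corollary \ref{det} compute all the other descendent $0$-cycles, with an arbitrary class of $A^*(X^N)$ inserted.

\subsubsection{}
Now let $\gamma_i\in H^{p_i,p_i'}(X)$ be cohomology classes of pure Hodge type. We read \eqref{V} in homology, using the holomorphic degree $p_i$ in $R_k$, on the part of $M_{N\cup0}$ of virtual dimension
$$k+1+\sum_i(a_i+p_i).$$
The resulting class $\bV_k(\Gamma)$ has homological degree $\sum(p_i-p_i')$.

\begin{tm}\label{odd}
For all $k\ge-1$ and all insertions of pure Hodge type,
$$\bV_k(\Gamma)=0\quad\text{in}\quad H_*(M_{N\cup0},\com).$$
\end{tm}

Taking degrees, we recover the full constraints $L_k$ of \cite[Theorem 3]{OP}. Pairing with $\ev_0^*H^{0,1}(X)$, we recover the odd constraints of \cite[Theorem 4]{OP}. The proof also explains why the operators depend on the Hodge decomposition: a holomorphic $1$-form receives the same coefficient as a point because it detects the motion of that point.

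\subsubsection{}
Theorem \ref{main} is sharp in three respects. The class $c$ cannot be replaced by another divisor class of degree $\chi$. The same formula fails for cycles of positive dimension. It also fails if the algebraic K\"unneth projector onto $H^1(X)$ is inserted. Moreover, in dimension greater than $1$ the second order terms of the Virasoro operators are not supported on the diagonal, so \eqref{V} has no direct analogue. Orbifold curves are not treated here.

\subsection{Plan of the paper}
Section \ref{fam} collects what we need about moving targets. In Section \ref{local}, every descendent $0$-cycle is written as a sum over set partitions of Hurwitz covers with universal contracted curves attached. The argument combines rigidification \cite{OP,MP} with the degeneration used in \cite{OPH}. The shape of the formula is that of the descendent correspondences of \cite{PP}.

Theorems \ref{main} and \ref{stat} are proven in Section \ref{vir}. The contracted curves are controlled by the cap, where rational equivalence is detected by degrees thanks to \cite{FP,GV}. Theorem \ref{odd} is deduced in Section \ref{secodd} by the method of Mumford, Bloch, and Srinivas \cite{Mu,BS}. The sharpness statements are proven in Section \ref{sharp}.

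\section{Moving targets}\label{fam}

\subsection{Overview}
A stationary insertion can be moved to a rational bubble by degenerating $X$. The insertion $\tau_a(1)$ cannot, but it becomes stationary once the image of the marking is regarded as a parameter. We therefore need targets varying over configuration spaces of $X$.

\subsection{Virtual classes}

\subsubsection{}
Let $\cX\to B$ be a family of connected pointed nodal curves over a variety $B$. A point of a fiber is \emph{interior} if it is neither nodal nor marked. An \emph{expansion} of a fiber inserts chains of rational curves at the nodes and marked points.

Let $M_T(\cX/B)$ be the space of stable predeformable maps to expansions of the fibers, with markings $T$ and given labelled profiles over the marked points. It is a Deligne-Mumford stack proper over $B$, and the markings map to interior points. We use the following standard properties. See \cite{Li,AF,Ki} for the constructions and \cite{PT,NSS} for targets moving in families of curves.

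\begin{enumerate}
\item[(a)] Let $\mathfrak M$ be the stack of pointed nodal curves. Let $K\to\mathfrak M$ parameterize predeformable stable maps to the fibers of the universal curve, without expansion. Let $\Exp(\cX/B)$ be the stack of expansions, which is flat over $B$. Then $M_T(\cX/B)$ is the open substack of
$$K\times_{\mathfrak M}\Exp(\cX/B)$$
with finite automorphism groups. Its virtual class is the virtual pull-back of $[\Exp(\cX/B)]$ along $K\to\mathfrak M$. In particular, it is compatible with Gysin pull-back on $B$.

\item[(b)] If $\cX$ is obtained by gluing $\cX_1$ and $\cX_2$ along marked sections, then $[M_T(\cX/B)]^{vir}$ is the push-forward of
$$\sum_{T=T_1\sqcup T_2}\ \sum_{|\mu|=d}\kappa(\mu)\,\big[M_{T_1}(\cX_1/B;\mu)\times_BM_{T_2}(\cX_2/B;\mu)\big]^{vir},$$
where $\kappa(\mu)=\prod\mu_j/|\Aut\mu|$.
\end{enumerate}
We will also contract unmarked rational tails of the target and stabilize the composite map. This operation is defined in families.

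\subsubsection{}
The virtual dimension over $B$ is $r+|T|$. For a map $f$ from $C$ to an expansion $X''$, the number $r$ is the degree of
$$\omega_C^{\log}\otimes f^*(\omega_{X''}^{\log})^{-1},$$
where the logarithmic poles are at the relative points only.

\begin{lm}\label{hur}
Let $T=\emptyset$. Then the moduli space is empty for $r<0$. For $r=0$, its virtual class over a nonsingular fiber is the sum of the Hurwitz covers unramified over the interior, each weighted by $1/|\Aut|$.
\end{lm}

\begin{proof}
The section $df$ of the above line bundle is nonzero on every noncontracted component. On a contracted component, the degree is positive by stability. Hence $r\ge0$. If $r=0$, there are no contracted components, and no nodes or ramification points over the interior. Stability then rules out expansions of a nonsingular fiber. The remaining covers are rigid and unobstructed.
\end{proof}

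\subsection{Rigidification}
Let $B'=\cX$. Let $\cX'\to B'$ be the Knudsen stabilization of $\cX\times_BB'$ along the diagonal section, and let $\sigma$ be the lift of that section. A rational component is inserted whenever the diagonal meets a node or a marked point, so $\sigma$ is interior. We do not regard $\sigma$ as marked.

\begin{lm}\label{rig}
Let $1\in T$. The space $M_T(\cX/B)$ is isomorphic to the locus $\{\ev_1=\sigma\}$ in $M_T(\cX'/B')$, compatibly with the domain curves, and
$$[M_T(\cX/B)]^{vir}=\sigma^![M_T(\cX'/B')]^{vir}.$$
\end{lm}

\begin{proof}
An expansion of a fiber of $\cX'$ is the same as an expansion of a fiber of $\cX$ together with an interior point. Indeed, the fiber of $\cX'$ is recovered by contracting the inserted components which do not contain the point. Hence
$$\Exp(\cX'/B')\to\Exp(\cX/B)$$
is the interior of the universal expansion, and is smooth of relative dimension $1$. After base change to $K$, the image of the marking $1$ defines a section, with image $\{\ev_1=\sigma\}$. The section identifies automorphism groups, so it identifies the stable loci. Smooth pull-back followed by Gysin restriction to a section is the identity, and both commute with the virtual pull-back of (a).
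\end{proof}

\subsection{Configuration spaces}

For a finite set $S$, let $X[S]$ be the Fulton-MacPherson space \cite{FM} of $S$ distinct interior points of $(X,q_1,\dots,q_m)$, obtained by iterating Knudsen stabilization. It is nonsingular, projective, and birational to $X^S$. Therefore
\begin{equation}\label{bir}
A_0(X[S])=A_0(X^S).
\end{equation}
The universal curve $\cX_S\to X[S]$ has marked sections $q_j$ and $\sigma_s$, $s\in S$.

Let $Y_{S,T}$ parameterize expansions of the fibers of $\cX_S$ with interior points indexed by $T$. The points may coincide, and every inserted component must contain one. In the language of \cite{Ha}, the points of $S$ are heavy and those of $T$ are light. The variety $Y_{S,T}$ is birational to $X^{S\sqcup T}$. Contracting the inserted components without markings defines an evaluation map
$$M_T(\cX_S/X[S])\to Y_{S,T}.$$

Let $w_t$ be the first Chern class of the dual of $\omega^{\log}$ at the point $t\in T$. Here the logarithmic poles are at the $q_j$ and the $\sigma_s$. Let $D_{tt'}$ be the Cartier divisor where $t$ and $t'$ coincide. Its normal bundle is the tangent line at the common point, so
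\begin{equation}\label{self}
D_{tt'}^2=D_{tt'}w_t=D_{tt'}w_{t'}.
\end{equation}
For a set partition $P$ of $T$, let $D_P\cong Y_{S,P}$ be the locus where the points of each block coincide.

For a polynomial $\varphi$, write
$$\varphi^\flat(w)=\frac{\varphi(w)-\varphi(0)}{w}.$$

\begin{lm}\label{light}
Let $1\in T$, and let $\rho:Y_{S\cup1,T\setminus1}\to Y_{S,T}$ be the birational morphism which makes the point $1$ light. Denote the classes $w_t$ of the source by $w'_t$. Then
$$\varphi(w'_t)=\rho^*\big(\varphi(w_t)-D_{1t}\,\varphi^\flat(w_1)\big).$$
\end{lm}

\begin{proof}
The sheaf $\omega^{\log}$ is compatible with pull-back to expansions. Marking $\sigma_1$ twists it by $\sigma_1$. Hence $w_t'=\rho^*(w_t-D_{1t})$. By \eqref{self}, we have $(w_t-D_{1t})^e=w_t^e-D_{1t}w_1^{e-1}$ for $e\ge1$.
\end{proof}

\section{Locality}\label{local}

\subsection{Local classes}

\subsubsection{}
Let $J$ be a nonempty set of markings, and let $\mu$ be a partition of $d$. Let $\bS_J(\mu)$ be the moduli space of possibly disconnected stable curves marked by $J$ and by the parts of $\mu$. We also allow connected components of genus $0$ with one or two marks, at least one of which is a part of $\mu$. The moduli space of such a component is taken to be a point.

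The \emph{cap} $\bC$ is $\proj^1$ relative to $\infty$. Stabilizing the domain gives a morphism
$$\st:M_J(\bC;\mu)\to\bS_J(\mu).$$

A curve of $\bS_J(\mu)$ can be attached, as a contracted curve, to any map with labelled profile $\mu$ over a point. The unstable components are contracted in the process: they leave a preimage unchanged, mark it, or join two preimages in a node. If a cap is glued to the target and then contracted, the resulting stable map depends on the map to the cap only through $\st$.

The group of \emph{local classes} is
$$\Loc_J=\bigoplus_{|\mu|=d}A_0(\bS_J(\mu)).$$

\subsubsection{}
Let $N=T\sqcup\bigsqcup_{s\in S}J_s$. Impose the profiles $\eta^j$ over $q_j$ and $\mu^s$ over $\sigma_s$. There is a proper morphism
$$\gl:M_T(\cX_S/X[S])\times\prod_{s\in S}\bS_{J_s}(\mu^s)\to M_N,$$
which attaches the curves, unmarks the $\sigma_s$, contracts the rational tails of the target, and stabilizes. For $u_s\in A_0(\bS_{J_s}(\mu^s))$ and an operational class $\Theta$ on the first factor, let
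$$\lang u\,|\,\Theta\rang_{S,T}=\prod_s\kappa(\mu^s)\cdot\gl_*\Big(\big(\Theta\cap[M_T(\cX_S/X[S])]^{vir}\big)_0\times\prod_su_s\Big).$$
The subscript $0$ denotes the $0$-dimensional part. We extend multilinearly to $u_s\in\Loc_{J_s}$.

For $T=\emptyset$ and $z\in A_0(X^S)$, we use \eqref{bir} to define
$$\bH(u;z)=\lang u\,|\,z\rang_{S,\emptyset}\in A_0(M_N).$$
If $z$ is a tuple of distinct interior points, then $\bH(u;z)$ is, by Lemma \ref{hur}, a weighted sum of Hurwitz covers with the curves $u_s$ attached over the points $z_s$.

\subsubsection{}
We will need to place several local classes at the same point. Let
$$\Lambda_J=\bigoplus_{Q}\ \bigotimes_{I\in Q}\Loc_I,$$
where $Q$ runs over the set partitions of $J$. Juxtaposition defines products $\Lambda_J\otimes\Lambda_{J'}\to\Lambda_{J\sqcup J'}$. We extend $\bH(u;z)$ to $u_s\in\Lambda_{J_s}$ by giving each tensor factor its own coordinate and pushing $z$ forward along the corresponding diagonal.

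Write $\bH^{\bC}_\mu$ for the operation $\bH$ on the cap with relative condition $\mu$. For $u\in\Lambda_J$, let
$$\bar u=\sum_{|\mu|=d}\st_*\bH_\mu^{\bC}(u;[0])\in\Loc_J.$$

\begin{lm}\label{bar}
For every target $X$ and every $z$,
$$\bH(u,u_2,\dots,u_n;z)=\bH(\bar u,u_2,\dots,u_n;z).$$
\end{lm}

\begin{proof}
By the moving lemma for $0$-cycles, we may assume $z$ is a tuple of distinct interior points. We may also assume $u$ is a product of $l$ local classes.

If $l=1$, the covers defining $\bar u$ are unions of cyclic covers, and $\bar u$ is the average of $u$ over $\Aut\mu$. The operation $\bH$ is invariant under relabelling.

If $l>1$, we may by \eqref{bir} use any point of the Fulton-MacPherson space over the required diagonal point. Choose one whose curve is $X\cup\proj^1$, joined at $z_1$, with $l$ distinct points on $\proj^1$. Apply (b). By Lemma \ref{hur}, both sides have $r=0$. The component $\proj^1$ contributes $\bar u$, since all points of $(\proj^1)^l$ are rationally equivalent.
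\end{proof}

\subsection{The locality formula}

\subsubsection{}
Fix an ordering of the markings and exponents $a_j\ge0$. Let $J$ be a set of markings, and denote its least element by $1$. Let $\com^*$ act on the cap with tangent weight $w$ at $0$. Since $\st$ is invariant, the equivariant push-forward gives
\begin{equation}\label{eqcap}
\st_*\Big(\ev_1^*[0]\prod_{j\in J}\psi_j^{a_j}\cap[M_J(\bC;\mu)]^{vir}\Big)\in A_*(\bS_J(\mu))[w]
\end{equation}
in each genus. Keep only the coefficients in $A_0$, and sum over $\mu$ and the genus. We obtain
$$C_J(w)=\sum_eC_J^{(e)}w^e\in\Loc_J[w].$$
The sum is finite: the genus is bounded below, and it is bounded above because the equivariant dimension of \eqref{eqcap} must be at most $0$.

Define polynomials $\varphi_J(w)=\sum_e\varphi_J^{(e)}w^e\in\Lambda_J[w]$ recursively by
\begin{equation}\label{phi}
\varphi_J(w)=\sum_{1\in I\subset J}C_I(w)\sum_{Q}\ \prod_{J'\in Q}\big(-\varphi_{J'}^\flat(w)\big),
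\end{equation}
where $Q$ runs over the set partitions of $J\setminus I$. They depend only on $d$ and the exponents.

When polynomials $\varphi_J(w_J)$ occur as arguments of $\bH$ together with a cycle on $Y_{S,P}$, we expand them, cap the powers of the $w_J$ with the cycle, and push the $0$-dimensional part forward to $X^{S\sqcup P}$.

\begin{pr}\label{locality}
For every operational class $\Xi$ on $Y_{S,T}$,
$$\Big\langle u\,\Big|\,\Xi\prod_{t\in T}\psi_t^{a_t}\Big\rangle_{S,T}=\sum_P\bH\Big(u,\big(\varphi_J(w_J)\big)_{J\in P}\,;\ \Xi\cap[D_P]\Big),$$
where $P$ runs over the set partitions of $T$.
\end{pr}

\subsubsection{}
\begin{proof}
We use induction on $|T|$, for all $S$ at once. Let $T=\emptyset$. By Lemma \ref{hur}, only $r=0$ and the $0$-dimensional part of $\Xi\cap[X[S]]$ contribute, and the formula is the definition of $\bH$.

\medskip
\noindent\emph{Step 1: degeneration.} Let $1$ be the least element of $T$. Apply Lemma \ref{rig} to $\cX_S$. The new base is $B'=X[S\cup1]$, and $\cX'$ is the curve $\cX_{S\cup1}$ with $\sigma=\sigma_1$ unmarked. Let
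$$\widetilde\cX=\mathrm{Bl}_{\sigma\times0}(\cX'\times\mathbf A^1)\to B'\times\mathbf A^1,$$
and let $\tilde\sigma$ be the proper transform of $\sigma\times\mathbf A^1$. Over $0\in\mathbf A^1$, the family is the union of $\cX_{S\cup1}$ and a bundle of caps. The zero section of the bundle is $\tilde\sigma$, and its normal bundle has first Chern class $w_1$.

Consider the locus $\{\ev_1=\tilde\sigma\}$ in the space of maps to $\widetilde\cX$, with the Gysin restriction of the virtual class. Contracting the cap extends both $\gl$ and the evaluation to $Y_{S,T}$ over all of $\mathbf A^1$. Pushing forward, we obtain a cycle class on $M_N\times\mathbf A^1$. Its restrictions to $1$ and $0$ agree. By Lemma \ref{rig}, the restriction to $1$ is the left side of the Proposition.

We compute the restriction to $0$ by (b). Let $I\ni1$ be the set of markings on the cap. The evaluation to $Y_{S,T}$ factors through
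$$\rho_I:Y_{S\cup1,T\setminus I}\to Y_{S,T},$$
which places all the points of $I$ at $\sigma_1$ and makes them light. The gluing map depends on the map to the cap only through $\st$. The bundle of caps is associated to the $\com^*$-action on $\bC$, so its contribution pushes forward to the class on $B'\times\bS_I(\mu)$ obtained from \eqref{eqcap} by setting $w=w_1$. Finally, an exterior product has dimension $0$ only if both factors do. Hence the left side equals
\begin{equation}\label{step}
\sum_{1\in I\subset T}\sum_e\Big\langle u,C_I^{(e)}\,\Big|\,\rho_I^*(w_1^e\,\Xi)\prod_{t\notin I}\psi_t^{a_t}\Big\rangle_{S\cup1,T\setminus I}.
\end{equation}

\medskip
\noindent\emph{Step 2: collecting terms.} Apply the induction hypothesis to each summand of \eqref{step}. We obtain a sum over set partitions $P'$ of $T\setminus I$, with a factor $\varphi_J(w'_J)$ for each block $J$.

The map $\rho_I$ sends $D_{P'}$ birationally onto $D_{P'\cup\{I\}}$. By Lemma \ref{light} and the projection formula, we may work on the latter after replacing each $\varphi_J(w'_J)$ by
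$$\varphi_J(w_J)-D_{1J}\,\varphi_J^\flat(w_1).$$
Expand the product, and let $Q\subset P'$ be the set of blocks for which the second term is chosen. The divisors $D_{1J}$, $J\in Q$, cut out the diagonal $D_P$, where $P$ is obtained by merging $I$ and the blocks of $Q$ into a single block $J_1$. The class of $\Lambda_{J_1}[w_1]$ placed at that block is
$$C_I(w_1)\prod_{J\in Q}\big(-\varphi_J^\flat(w_1)\big).$$
For fixed $P$, the sum over $I$ and $Q$ is $\varphi_{J_1}(w_1)$ by \eqref{phi}.
\end{proof}

\subsubsection{}
For $S=\emptyset$, the class $w_J$ is the pull-back $c_J$ of $c$ from the factor $J$ of $X^P$. Let $\Delta_P:X^P\to X^N$ be the diagonal. For $\Xi\in A^*(X^N)$, Proposition \ref{locality} gives
\begin{equation}\label{loc}
\Big\langle\ev^*(\Xi)\prod_{i\in N}\psi_i^{a_i}\Big\rangle=\sum_P\bH\Big(\big(\varphi_J(c_J)\big)_{J\in P}\,;\ \Delta_P^*\Xi\Big).
\end{equation}

\subsection{Nodes}

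The map $\iota$ is defined only on a closed substack, so the nodal terms of \eqref{V} require a separate statement. We take $0$ to be the least marking.

\begin{pr}\label{node}
For $0\in J$, there are polynomials $\varphi^{a,b}_J(w)\in\Lambda_J[w]$, depending only on $a$, $b$, $d$, and the exponents, for which
$$\Big\langle\delta_{a,b}(y)\,\ev^*(\Xi)\prod_{i\in N}\psi_i^{a_i}\Big\rangle=\sum_P\bH\Big(\varphi^{a,b}_{J_0}(c_{J_0}),\big(\varphi_J(c_J)\big)_{J\ne J_0};\ \Delta_P^*([y]\times\Xi)\Big).$$
Here $P$ runs over the set partitions of $N\cup0$, and $J_0$ is the block containing $0$.
\end{pr}

\begin{proof}
Degenerate $X$ to the normal cone of $y$. Impose by Gysin restriction that both $+$ and $-$ map to the proper transform of $y\times\mathbf A^1$. On this locus, $\iota$ and the contraction of the cap are defined over all of $\mathbf A^1$.

Step 1 above now yields \eqref{step} with $S=\emptyset$, with $0$ in place of $1$, and with $[y]\times\Xi$ in place of $\Xi$. The polynomial $C_I(w)$ is replaced by the constant
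$$C_I^{a,b}=\sum_\mu\st_*\Big\langle\delta_{a,b}(0)\prod_{i\in I\setminus0}\psi_i^{a_i}\Big\rangle^{\bC}_\mu.$$
Step 2 is unchanged. We define $\varphi_J^{a,b}$ by \eqref{phi}, using $C_I^{a,b}$ in place of $C_I(w)$.
\end{proof}

\section{Virasoro constraints for $0$-cycles}\label{vir}

\subsection{The cap}

\subsubsection{}
We use three known results.

\begin{enumerate}
\item[(A)] (Faber and Pandharipande \cite{FP}.) Consider $\proj^1$ relative to any number of points. For connected domains, the push-forward of $\Gamma\cap[M_N]^{vir}$ to the moduli space of stable curves, marked by $N$ and the relative points, lies in the tautological Chow ring. For disconnected domains, the push-forward is the exterior product of the connected ones.

\item[(B)] (Graber and Vakil \cite{GV}.) The tautological $0$-cycles on $\Mbar_{g,n}$ form a $1$-dimensional space. It is spanned by any curve with only rational components.

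\item[(C)] (Okounkov and Pandharipande \cite[Theorem 3]{OP}, for the cap.) Let $\omega$ be the point class. Let $Z$ be the generating series of the disconnected invariants of $\bC$ with a fixed relative condition, with variables $t^0_a$ and $t^1_a$ for $\tau_a(1)$ and $\tau_a(\omega)$. Write $\partial[\tau]$ for the derivative which inserts $\tau$. Then $L_kZ=0$ for all $k\ge-1$, where $\chi=1$ and
\begin{align*}
L_k={}&-\partial[R_k\tau_1(1)]+\sum_{a\ge0}\Big(t^0_a\,\partial[R_k\tau_a(1)]+t^1_a\,\partial[R_k\tau_a(\omega)]\Big)\\
&+\frac\chi2\sum_{a+b=k-2}(a+1)!\,(b+1)!\,\frac{\partial^2}{\partial t^1_a\,\partial t^1_b}+\epsilon_k .
\end{align*}
Here $\epsilon_{-1}=t_0^0t_0^1$, $\epsilon_0=\frac\chi2(t_0^0)^2$, and $\epsilon_k=0$ for $k\ge1$.
\end{enumerate}

\begin{pr}\label{cap}
For the cap with any relative condition, $\st_*\bV_k(\Gamma)=0$.
\end{pr}

\begin{proof}
The maps $s_i$ and $\iota$ induce gluing maps on the stabilized domains. By (A), the restriction of $\st_*\bV_k(\Gamma)$ to a connected component of $\bS_{N\cup0}(\mu)$ is a sum of exterior products of tautological $0$-cycles. By (B), it suffices to show that its degree is $0$.

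The degree is a product over the connected components of the domain. The factor belonging to the component which contains the marking $0$ is the degree of a cycle $\bV_k$ on a space of maps with connected domains.

Sum $Z$ over all relative conditions, using one variable for each size of part. The result is $e^F$, where $F$ is the series of connected invariants. Apart from the term $\epsilon_k$, which concerns only exceptional components, the coefficients of $e^{-F}L_ke^F$ are exactly these connected degrees. The terms $\partial^2F$ and $\partial F\,\partial F$ correspond to nonseparating and separating nodes. The coefficients vanish by (C).
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\subsubsection{}
Expand the first two terms of \eqref{V} by \eqref{loc}, and the third by Proposition \ref{node}. The operation $s_{i*}$ commutes with $\bH$: it acts on the local class containing $i$ by attaching a $\proj^1$ with the markings $i$ and $0$. All three terms are therefore sums over set partitions $P$ of $N\cup0$.

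For a block $J$, let
$$\gamma_J=\prod_{i\in J\setminus0}\gamma_i,\qquad p_J=\sum_{i\in J\setminus0}p_i.$$
A block not containing $0$ contributes the same factor $\varphi_J(c)\,\gamma_J$ to all three terms. The contributions of the block $J_0\ni0$ add up to $U_{J_0}(c)\,\gamma_{J_0}$ for a polynomial
$$U_{J_0}(w)\in\Lambda_{J_0}[w].$$

A connected component of degree $0$ of a glued domain lies entirely in one local class. So discarding the exceptional components amounts to discarding certain summands of $U_{J_0}$, and we do so.

The cycles on $X^P$ are exterior products, and only their $0$-dimensional parts contribute. Let $u_J\in\Lambda_J$ be the coefficient of $w^{1-p_J}$ in $U_J(w)$ if $0\in J$, and in $\varphi_J(w)$ otherwise. For $p_J\ge2$, we set $u_J=0$. Then
\begin{equation}\label{anom}
\bV_k(\Gamma)=\sum_P\bH\Big((u_J)_{J\in P}\,;\ \prod_{J\in P}c^{1-p_J}\gamma_J\Big),
\end{equation}
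where the product is exterior and only partitions with all $p_J\le1$ occur.

The class $u_J$ depends only on $k$, $d$, and the integers $a_i,p_i$ for $i\in J\setminus0$. It does not depend on $X$, on the relative conditions, or on the other markings.

\subsubsection{}
We claim that
\begin{equation}\label{null}
\bar u_J=0\quad\text{whenever }0\in J.
\end{equation}
We argue by induction on $|J|$, and may assume $p_J\le1$.

Apply \eqref{anom} to the cap with $N=J\setminus0$. Take $\gamma_i$ to be $1$ or a point according as $p_i$ is $0$ or $1$. If $P$ has more than one block, the block containing $0$ is smaller than $J$. The corresponding term vanishes by the induction hypothesis and Lemma \ref{bar}.

On the cap, $c$ is the class of a point. The remaining term is therefore $\bH^{\bC}_\mu(u_J;[0])$. Its push-forward by $\st$ vanishes for every $\mu$ by Proposition \ref{cap}. This proves \eqref{null}.

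Now let $X$ be arbitrary. By \eqref{null} and Lemma \ref{bar}, every term of \eqref{anom} is zero. \qed

\subsection{Evaluation of the descendent $0$-cycles}

\subsubsection{}
\begin{proof}[Proof of Theorem \ref{stat}]
Since the $x_i$ are distinct, only the partition into singletons contributes to \eqref{loc}. The local class at $x_i$ is
$$\varphi^{(0)}_{\{i\}}=\sum_\mu\st_*\lang\tau_{a_i}(\omega)\rang^{\bC}_\mu .$$

We apply the product rule of (A). An unmarked connected component of genus $g$ and profile $\lambda$ has virtual dimension $2g-2+|\lambda|+\ell(\lambda)$. Only $g=0$ and $\lambda=(1)$ can contribute to a $0$-cycle, and the contribution is $1$. The marked component has some profile $\lambda$ and genus $g=g(a_i,\lambda)$. By the $1$-point formula of \cite{OPH}, its connected invariant with labelled relative points is
$$\frac1{|\lambda|!}\,[z^{2g}]\,\cS(z)^{|\lambda|-1}\prod_j\cS(\lambda_jz).$$
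By (A) and (B), its class is this multiple of a curve with rational components.

The parts of $\mu$ lying on the marked component form the subset $B_i$. In the weight $\kappa(\mu)$, the factor $1/|\Aut\mu|$ removes the labelling over $x_i$, and $\prod\mu_j=\prod\lambda_j$.
\end{proof}

\subsubsection{}
Since $c^2=0$, only the coefficients $\varphi_J^{(0)}$ and $\varphi_J^{(1)}$ enter \eqref{loc}. By Lemma \ref{bar}, they may be replaced by $\bar\varphi_J^{(0)}$ and $\bar\varphi_J^{(1)}$.

\begin{cor}\label{det}
The classes $\bar\varphi_J^{(0)}$ and $\bar\varphi_J^{(1)}$ are combinations of curves with only rational components. The coefficients are recursively determined by Hurwitz numbers and the numerical invariants of the cap.
\end{cor}

\begin{proof}
Apply \eqref{loc} to the cap with $N=J$, push forward by $\st$, and sum over $\mu$. The partition with one block contributes $\bar\varphi_J^{(1)}$ if $\Xi=1$, and $\bar\varphi_J^{(0)}$ if $\Xi$ is a point class at one marking.

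The left side is tautological by (A). By induction and Lemma \ref{bar}, each of the other terms on the right is obtained by attaching curves with rational components to a sum of Hurwitz covers of $\proj^1$. These terms are also tautological by (A). By (B), all the terms are determined by their degrees on the components of $\bS_J(\mu)$.
\end{proof}

\section{Odd classes}\label{secodd}

\subsection{Proof of Theorem \ref{odd}}

By multilinearity, we may assume each $\gamma_i$ is the identity, the class of a point, or a class of type $(1,0)$ or $(0,1)$. Let $E$ be the set of markings with classes of type $(1,0)$, and let $E'$ be the set of those with classes of type $(0,1)$. Let $M$ be the nonexceptional part of $M_{N\cup0}$ of the prescribed virtual dimension.

We first define an algebraic cycle
$$\mathcal V\in A_{|E|}(X^E\times M)$$
by formula \eqref{V}, with the following changes. For $i\in E$, we replace $\gamma_i$ by the diagonal of $X\times X$, viewed as a point moving with the coordinate $i$ of $X^E$, and we keep $p_i=1$. For $i\in E'$, we replace $\gamma_i$ by $1$, and we keep $p_i=0$.

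The Gysin restriction of $\mathcal V$ to any point of $X^E$ vanishes by Theorem \ref{main}. We now follow \cite{BS}. All the data are defined over a finitely generated subfield of $\com$, and a very general point of $X^E$ is a geometric generic point over that field. Field extension is injective on rational Chow groups, so $\mathcal V$ vanishes on the generic fiber. By the localization sequence, $\mathcal V$ is represented by subvarieties whose images in $X^E$ have dimension less than $|E|$. If $E$ is empty, this just says $\mathcal V=0$.

The holomorphic $|E|$-form $\bigwedge_{i\in E}\gamma_i$ on $X^E$ pulls back to zero on a resolution of each such subvariety. Hence
$$\mathrm{pr}_{M*}\Big(\prod_{i\in E}\gamma_i\cap[\mathcal V]\Big)=0\quad\text{in}\quad H_*(M,\com).$$
Cap this equation with $\prod_{i\in E'}\ev_i^*(\gamma_i)$. The maps $s_i$ and $\iota$ commute with evaluation. By the projection formula, the left side becomes $\bV_k(\Gamma)$, up to an overall sign. \qed

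\subsection{The numerical constraints}

\subsubsection{}
If $|E|=|E'|$, then $\bV_k(\Gamma)$ lies in $H_0$. A class $\alpha$ of type $(1,0)$ and a class $\beta$ of type $(0,1)$ enter through
$$R_k\tau_a(\alpha)=P_k(a+1)\,\tau_{a+k}(\alpha),\qquad R_k\tau_a(\beta)=P_k(a)\,\tau_{a+k}(\beta).$$
These are the odd terms of the operators $L_k$ of \cite{OP}. So $\deg\bV_k(\Gamma)=0$ is the coefficient of $\Gamma$ in the full Virasoro constraint. If $|E|\ne|E'|$, every invariant in that coefficient vanishes for reasons of Hodge type.

\subsubsection{}
If $|E|=|E'|+1$, then $\bV_k(\Gamma)$ lies in $H_1$. Pair it with $\ev_0^*(\beta)$ for $\beta\in H^{0,1}(X)$. All terms involving $c$ vanish. For $k\ge0$, we obtain
$$(k+1)!\int\tau_{k+1}(\beta)\,\Gamma=\sum_{i\in N}\pm P_k(a_i+p_i)\int\tau_{a_i+k}(\beta\gamma_i)\prod_{j\ne i}\tau_{a_j}(\gamma_j),$$
where the integrals are against the virtual classes and the signs are those of the Koszul rule. For $k=-1$, the exceptional components add the usual classical term.

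These equations are the constraints $\bar D_k$ of \cite{OP}. The constraints $D_k$ are their complex conjugates.

\section{Sharpness}\label{sharp}

\subsection{Curves}
Let $m=0$ and $k=0$, and consider connected maps of degree $1$ and genus $h$. The moduli space with markings $N$ is $X[N]$, and the virtual class is the fundamental class. Let $K=-c$ be the canonical class of $X$, and let $\Delta$ be the diagonal of $X^2$.

\subsubsection{}
Let $N=\{1\}$. On $M_{\{0,1\}}=X^2$, we have $\psi_0=K_0+\Delta$.

Take $\Gamma=\tau_0(x)$, and replace $c$ in \eqref{V} by a divisor class $c'$. The result is $-(K+c')\times[x]$. It vanishes only for $c'=c$.

Next, take $\Gamma=\tau_0(1)$, and do not restrict to the $0$-dimensional part. Formula \eqref{V} then gives the nonzero $1$-cycle $-\Delta$.

\subsubsection{}
One might hope to include the odd cohomology in Theorem \ref{main} through algebraic correspondences. Let $h\ge2$, let $o=K/(2h-2)$, and let
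$$\varpi=\Delta-o\times X-X\times o$$
be the K\"unneth projector onto $H^1(X)$.

Averaging the numerical constraint $L_0$ with its complex conjugate assigns $p=\frac12$ to every odd class. So \eqref{V} defines a $0$-cycle of degree $0$ for
$$N=\{1,2\},\qquad\Gamma=\psi_1\ev^*(\varpi),\qquad p_1=p_2=\tfrac12 .$$
We show that this cycle need not vanish.

Let $z=(K_1+\Delta)\,\varpi\in A_0(X^2)$ be the cycle $\lang\Gamma\rang$. On the universal curve $\pi:M_{\{0,1,2\}}\to X^2$, we have
$$\psi_1=\pi^*\psi_1+[s_1],\qquad\psi_0\,[s_1]=0.$$
The class $\psi_0+\ev_0^*c$ pushes forward to $\Delta_{01}+\Delta_{02}$ on $X^3$. After push-forward to $X^3$, formula \eqref{V} becomes
$$-\big(s_{1*}z+s_{2*}z+s_{1*}(c\varpi)\big)+\tfrac32s_{1*}z+s_{1*}(c\varpi)+\tfrac12s_{2*}z=\tfrac12(s_{1*}-s_{2*})z,$$
where $c$ is inserted at the marking $1$.

The part of $z$ supported on $\Delta$ cancels. The rest is
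$$\xi=K_1\varpi=\Delta_*K-K\times o.$$
The projection of $\xi$ to the second factor is zero. Projecting $X^3$ to the coordinates $0$ and $2$, we are therefore left with $\frac12\xi$. The cycle $\xi$ is a nonzero multiple of the Faber-Pandharipande cycle, which does not vanish for a very general curve of genus at least $4$ by Green and Griffiths \cite{GG}.

\subsection{Higher dimension}
Let the target have dimension $n\geq 1$, and let $\mu$ act on $H^{p,q}$ by $p-\frac n2$. Up to a constant, the second order term of $L_1$ inserts the correspondence $\mu^2-\frac14$ at two new markings. To glue these markings as in \eqref{V}, the correspondence must be supported on the diagonal. It would then act on cohomology by a scalar. Comparing the eigenvalues on the identity and on an ample class gives
$$\big(\tfrac n2\big)^2=\big(\tfrac n2-1\big)^2,$$
so $n=1$.

\end{document}
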